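\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\La}{\Lambda}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Berk}{\mathrm{Berk}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\tCH}{\widetilde{\mathrm{CH}}{}}
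\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\newcommand{\resprod}{\sideset{}{'}\prod}

\begin{document}
\title{A Tate--Poitou sequence for higher zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the local to global principle of Haas and L\"uders for higher zero-cycles to a long exact sequence. Over number fields it holds for every ring of $S$-integers and every modulus $n$, invertible or not. We show that the associated Tate--Shafarevich groups are finite in all degrees, with no assumption on the reduction, and we determine their duals. For a variety over a number field we bound their orders independently of $n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a global field with set of places $P_K$, let $X$ be a smooth projective variety of dimension $d$ over $K$, and put $X_v=X\otimes_KK_v$. Fix a positive integer $n$ which is invertible in $K$. We write $\La=\Z/n\Z$ and $A^\vee=\mathrm{Hom}(A,\Q/\Z)$. Conjectures of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predict which families of local zero-cycles on $X$ can be approximated by global ones (see \cite{CT99}). Haas and L\"uders proposed a version for higher Chow groups.

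\begin{conj}[{\cite[Conj. 1.3]{HL}}]\label{conj}
The following complex is exact:
\[
\CH^i(X,a,\La)\to\resprod_{v\in P_K}\CH^i(X_v,a,\La)\to H_\et^{2d+2-2i+a}(X,\mu_n^{\otimes d+1-i})^\vee .
\]
\end{conj}

Their main theorem concerns higher zero-cycles, the case $i=d+1$, and includes integral models. Let $S\subset P_K$ be non-empty and contain the archimedean places. Let $\X$ be a regular scheme, flat and projective over the ring $\O_S$ of $S$-integers, with generic fibre $X$. Put
\[
\Sha_a(\X,\La)=\ker\Big[\CH^{d+1}(\X,a,\La)\to\prod_{v\in S}\tCH^{d+1}(X_v,a,\La)\Big].
\]
The tilde indicates a modification at the archimedean places (Definition \ref{def:mod}). In \cite[Thm. 1.5]{HL} the three-term sequence for $\X$ is shown to be exact, and $\Sha_a$ is shown to surject onto its \'etale counterpart, under three hypotheses:
\begin{enumerate}
\item[(a)] $S$ or its complement is finite;
\item[(b)] $n$ is invertible in $\O_S$;
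\item[(c)] $n$ is odd or $K$ has no real place.
\end{enumerate}
The same theorem gives the finiteness of $\Sha_a$ for function fields. For number fields it does so only if $a=1$ and if, for each $v\mid n$, there is a model of $X_v$ whose special fibre has at worst isolated ordinary quadratic singularities. In \cite[Sec. 5]{HL} two problems are left open: whether the three-term sequences are the pieces of one long exact sequence, and whether $\Sha_a$ vanishes for $S=P_K$.

Our main theorem removes all these restrictions and solves the first problem.

\begin{theorem}\label{main}
Let $K$, $S$, $\X$ and $n$ be as above, with none of \textup{(a), (b), (c)} assumed.
\begin{enumerate}
\item There is a long exact sequence
\[
\cdots\to H^{a+1}_\et(\X,\La)^\vee\to\CH^{d+1}(\X,a,\La)\to\resprod_{v\in S}\tCH^{d+1}(X_v,a,\La)\to H^a_\et(\X,\La)^\vee\to\cdots
\]
ending in $H^1_\et(\X,\La)^\vee\to\CH^{d+1}(\X)/n\to0$. The map out of the restricted product is the sum of the local duality pairings.
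\item For every $a\ge0$ the group $\Sha_a(\X,\La)$ is finite, and it surjects onto the corresponding kernel in \'etale motivic cohomology.
\item The dual of $\Sha_a(\X,\La)$ is the group of classes $\xi\in H^{a+1}_\et(\X,\La)$ which are orthogonal to $\tCH^{d+1}(X_v,a+1,\La)$ for all $v\in S$. At a finite place of a number field, this condition says that $\xi_v$ comes from the cohomology $H^{a+1}(X_v^\Berk,\La)$ of the topological space underlying the Berkovich analytification.
\end{enumerate}
\end{theorem}

For a number field, $n$ is thus arbitrary, and one may for instance take $\O_S=\Z$. For $S=P_K$ the finiteness is uniform in $n$.

\begin{theorem}\label{uniform}
Let $K$ be a number field and $S=P_K$. There is an integer $c\geq1$, depending only on $X$, such that the order of $\Sha_a(X,\Z/n\Z)$ divides $c$ for all $a$ and $n$. In particular, for $n$ prime to $c$ and $a\ge1$ there is an exact sequence
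\[
0\to\CH^{d+1}(X,a,\La)\to\resprod_{v\in P_K}\tCH^{d+1}(X_v,a,\La)\to H^a_\et(X,\La)^\vee\to0 .
\]
\end{theorem}

Since $\CH^{d+1}(X,a)/n$ injects into $\CH^{d+1}(X,a,\La)$, we may pass to the limit.

\begin{corollary}
If $K$ is a number field, then for every $a$ the map
$\varprojlim_n\CH^{d+1}(X,a)/n\to\prod_v\varprojlim_n\CH^{d+1}(X_v,a)/n$ has finite kernel.
\end{corollary}

The constant $c$ cannot always be taken to be $1$ (Remark \ref{GW}). So the second problem has a negative answer in general and, over number fields, a positive one away from finitely many primes. The codimension $d+1$ cannot be lowered: Conjecture \ref{conj} fails for each $1\le i\le d$ (Remark \ref{lower}). We do not treat coefficients divisible by the characteristic of a function field. For related results, see \cite{Hi25} on curves and \cite{HS26} on codimension at least $d+2$.

As in \cite{HL}, we compare higher Chow groups with \'etale cohomology through Kato's complexes, following Jannsen and Saito \cite{JS}, and we use the Hasse principles of Jannsen \cite{Ja16} and Kerz--Saito \cite{KS12}. For invertible $n$ the \'etale sequence is due to Saito \cite{Sa89} and Geisser--Schmidt \cite{GS18}. We make the comparison for complexes with compact support. This yields the long exact sequence, and it yields the finiteness of $\Sha_a$ without any local finiteness statement.

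To remove (b) one needs Kato's conjecture \cite[Conj. 5.1]{Ka86} over $\Z_p$, which \cite{KS12} proves for $n$ prime to $p$. In Sections \ref{sec:val} and \ref{sec:kato} we include a proof for all $n$, in a form which also gives the last sentence of Theorem \ref{main}. It follows the Lefschetz method of \cite{JS,KS12}, but replaces Gabber's alterations by de Jong's Galois alterations and a Godeaux--Serre construction. The link between Kato homology and quotients by finite groups appears in \cite{KS13}. Apart from that last sentence, this part of the paper is not needed when (b) holds. In particular Theorem \ref{uniform} does not depend on it.

\section{Cycle complexes and restricted products}

Let $Z$ be separated and of finite type over $\O_S$, over $K_v$, or over the valuation ring $\O_v$ of $K_v$. For $z\in Z$ above a point $b$ of the base, let $\delta(z)$ be the transcendence degree of $k(z)/k(b)$, increased by $1$ if $k(b)$ is infinite. Let $\Z^c$ be Bloch's complex of cycles of $\delta$-dimension zero \cite{Ge10}, and put
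\[
M(Z)=R\Gamma_{\mathrm{Zar}}(Z,\Z^c/n),\quad M^\et(Z)=R\Gamma_\et(Z,\Z^c/n),\quad Q(Z)=\mathrm{cone}[M(Z)\to M^\et(Z)].
\]
We index homologically. If $Z$ has pure $\delta$-dimension $N$, then $H_aM(Z)=\CH^N(Z,a,\La)$. If moreover $Z$ is regular and $n$ is invertible on $Z$, then $H_aM^\et(Z)=H^{2N-a}_\et(Z,\mu_n^{\otimes N})$. Both $M$ and $M^\et$ have localization triangles, see \cite{Le01} and \cite[Sec. 7]{Ge10}. When $K$ has positive characteristic we only use these complexes for schemes smooth over a field or a discrete valuation ring. There the \'etale statements follow from \cite[Thm. 1.2]{Ge04} and purity.

By the Beilinson--Lichtenbaum theorem for fields, the niveau spectral sequence of $Q(Z)$ is concentrated in the rows $j\le-1$, where it reads
\begin{equation}\label{niveau}
E^1_{i,j}=\bigoplus_{\delta(z)=i}H^{i-j}_\et(k(z),\La(i))\ \Longrightarrow\ H_{i+j}Q(Z).
\end{equation}
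The row $j=-1$ is, up to sign, Kato's complex $KC(Z)$ \cite{Ka86,JSS}. We denote its homology by $KH_i(Z)$. For varieties over $K$ or $K_v$ our degrees exceed the customary ones by $1$. The other rows vanish unless $n$ is even and some $k(z)$ is formally real. When they vanish, we obtain the exact sequence of \cite{JS}:
\begin{equation}\label{JSseq}
\cdots\to KH_{a+2}(Z)\to H_aM(Z)\to H_aM^\et(Z)\to KH_{a+1}(Z)\to\cdots
\end{equation}

\begin{definition}\label{def:mod}
For finite $v$ put $\tilde M(X_v)=M(X_v)$ and $\tilde M^\et(X_v)=M^\et(X_v)$. For archimedean $v$ let $G_v=\mathrm{Gal}(\C/K_v)$. Push-forward of cycles maps the derived coinvariants $M(X_v\otimes\C)_{hG_v}$ to $M(X_v)$, and hence to $M^\et(X_v)$. Let $\tilde M(X_v)$ and $\tilde M^\et(X_v)$ be the cones of these two maps. We set $\tCH^{d+1}(X_v,a,\La)=H_a\tilde M(X_v)$.
\end{definition}

The cone of $\tilde M(X_v)\to\tilde M^\et(X_v)$ is always $Q(X_v)$. Since \eqref{niveau} vanishes over $\C$, for archimedean $v$ the complex $\tilde M^\et(X_v)$ is the cone of the norm map of $M^\et(X_v\otimes\C)$. It therefore computes Tate cohomology, as in \cite{Sa89,GS18}. Under (c) the modified archimedean groups are zero, and this is how we read the sequences of \cite{HL}. Some such convention is needed already for $d=0$, $a=2$.

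Call a finite place $v$ \emph{good} for a given projective model $\X$ of $X$ if $\X_{\O_v}$ is smooth and $v\nmid n$. The restricted product consists of the families whose component at almost every good place comes from $H_aM(\X_{\O_v})$, and similarly in the \'etale case.

\begin{lemma}\label{inj}
If $v$ is good, the maps $H_aM(\X_{\O_v})\to H_aM(X_v)$ and $H_aM^\et(\X_{\O_v})\to H_aM^\et(X_v)$ are injective.
\end{lemma}
\begin{proof}
The derived direct image of $\mu_n^{\otimes d+1}$ on $\Spec\O_v$ has locally constant cohomology sheaves, so it comes from a complex of $G_{k(v)}$-modules. A section of $G_{K_v}\to G_{k(v)}=\hat\Z$ therefore splits the second map. The two maps have the same source by \eqref{JSseq} and Theorem \ref{known}(2) below.
\end{proof}

\section{Duality in \'etale cohomology}

Let $B$ be the spectrum of $\Z_p$, or of $\O_T$ for a finite non-empty set $T$ of places containing the archimedean ones. For $f:Z\to B$ separated and of finite type, Geisser's duality theorem \cite[Sec. 4 and 7]{Ge10} gives
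\begin{equation}\label{geisser}
Rf_*(\Z^c/n)\simeq R\mathcal{H}om(Rf_!\La,\mathbb{G}_m)[2]
\end{equation}
on $B_\et$, compatibly with localization and proper push-forward. Here $n$ need not be invertible on $B$. For $B=\Spec\Z_p$ with closed point $s$, local duality \cite[II.1]{Mi06} then shows that
\begin{equation}\label{locdual}
H^\et_a(Z,\La):=H_{a-1}M^\et(Z)\cong H^a_s(B,Rf_!\La)^\vee
\end{equation}
and that this group is finite. At every finite place, Poincar\'e and Tate duality give $H_aM^\et(X_v)\cong H^a_\et(X_v,\La)^\vee$.

Now let $B=\Spec\O_T$ and let $f:\X_T\to B$ be a regular flat projective model of $X$. Define
\[
M_c(T)=\fib\Big[M(\X_T)\to\bigoplus_{v\in T}\tilde M(X_v)\Big],
\]
and define $M_c^\et(T)$ in the same way. By proper base change $M_c^\et(T)=R\Gamma_c(B,\mathcal G)$, where $\mathcal G=Rf_*(\Z^c/n)$ and compact supports are understood as in \cite[II.2]{Mi06}.

\begin{proposition}\label{etdual}
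There are isomorphisms of finite groups $H_aM^\et_c(T)\cong H^{a+1}_\et(\X_T,\La)^\vee$. For $T\subset T'$, the natural map $M_c^\et(T')\to M_c^\et(T)$ is dual to restriction. Up to sign, the boundary map from $H_{a+1}\tilde M^\et(X_v)$ is given by the local pairing.
\end{proposition}
\begin{proof}
The complex $\mathcal F=Rf_*\La$ is bounded and constructible. By \eqref{geisser} and the trace $H^3_c(B,\mathbb G_m)=\Q/\Z$, cup product pairs the exact sequence
\[
\cdots\to H^{-a}_c(B,\mathcal G)\to H^{-a}(B,\mathcal G)\to\bigoplus_{v\in T}\tilde H^{-a}(K_v,\mathcal G)\to\cdots
\]
with the corresponding sequence for $\mathcal F$. On the second and third terms these are perfect pairings of finite groups, by Artin--Verdier and Tate duality \cite[II.3 and I.2]{Mi06}. The five lemma gives the isomorphism. The two compatibilities are those of the cup product and the trace.
\end{proof}

\section{Spaces of valuations}\label{sec:val}

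For a ring $A$, let $A^\beth$ be the compact Hausdorff space of multiplicative non-archimedean seminorms $A\to[0,1]$. For a quasi-compact separated scheme $Y$, the spaces attached to a finite affine covering glue along closed subsets to a compact Hausdorff space $Y^\beth$ (cf. \cite{Th07}). Its points are the real valuations on residue fields of $Y$ which have a centre on $Y$. Closed immersions and quasi-compact open immersions induce closed embeddings. Hence the sheaf cohomology of $Y^\beth$ with constant coefficients has Mayer--Vietoris sequences for open coverings of $Y$. It also turns cofiltered limits of schemes with affine transition maps into colimits.

The next proof adapts the homotopies of Berkovich and Thuillier \cite{Th07} and their Witt vector analogue due to Kedlaya \cite{Ke13}.

\begin{proposition}\label{link}
Let $(R,\m)$ be a regular local ring of dimension $e\ge1$ whose residue field $k$ has characteristic $p$ and a finite $p$-basis. Then $L(R)=\{v\in R^\beth:\max v(\m)=\frac12\}$ is contractible.
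\end{proposition}
\begin{proof}
\emph{Step 1: untilting.} Let $P$ be a perfect $\F_p$-algebra and $w\in P^\beth$. For $b=\sum[c_j]p^j\in W(P)$ put $\bar b=c_0$ and $\|b\|=\sup_jw(c_j)$. This is a submultiplicative non-archimedean seminorm. Suppose that $\phi\in W(P)$ satisfies $\|\phi\|\le\frac12$, and let $D$ be the completed residue field of $w$. Then $W(\O_D)/(p-\phi)$ is the valuation ring of an untilt of $D$ (see \cite[Sec. 5]{Ke13}). This gives a multiplicative seminorm $|\cdot|_w$ on $W(P)/(p-\phi)$ with $|[c]|_w=w(c)$. We have $|b|_w\le\|b\|$ and $|p|_w\le\frac12$. Therefore
\begin{equation}\label{stable}
|b|_w=w(\bar b)\quad\text{whenever } w(\bar b)>\tfrac12\|b\|.
\end{equation}

For fixed $\phi$ and $b$, the value $|b|_w$ is continuous in $w$. To see this, put $b_0=b$, write $b_i=[\bar b_i]+pb_i'$, and set $b_{i+1}=[\bar b_i]+\phi b_i'$. If $b_i$ satisfies the inequality in \eqref{stable}, so does $b_{i+1}$. Otherwise $\|b_{i+1}\|\le\frac12\|b_i\|$. Thus $|b|_w$ differs from the continuous function $w(\bar b_i)$ by at most $2^{-i}$.

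\emph{Step 2: coordinates.} Completion does not change $L(R)$. By Cohen's theorem we may assume that $R=\tilde R/(p-f)$, where $\tilde R=W_k[[x_1,\dots,x_e]]$, the ring $W_k$ is a Cohen ring, and $f\in(x_1,\dots,x_e)$. Let $x_{e+1},\dots,x_m\in W_k$ lift a $p$-basis of $k$. Then $x_1,\dots,x_m$ is a $p$-basis of $\tilde R/p$, so the cotangent complex of $\tilde R$ over $\Z[x_1,\dots,x_m]$ vanishes modulo $p$. This gives the following lifting property.
\begin{enumerate}
\item[(L)] If $A$ is complete for an ideal $J\ni p$, then a homomorphism $\tilde R\to A/J$, together with lifts of the images of $x_1,\dots,x_m$, determines a unique lift $\tilde R\to A$.
\end{enumerate}
In particular, a homomorphism $\rho$ from $\tilde R$ to a $p$-adically complete ring $A$ has a Taylor expansion $\rho_u:\tilde R\to A[[u_1,\dots,u_m]]$, with $x_i\mapsto\rho(x_i)+u_i$. Let $P$ be the perfect closure of $\tilde R/p$, and let $\sigma:\tilde R\to W(P)$ be the lift with $\sigma(x_i)=[x_i]$. Put $L(P)=\{w\in P^\beth:\max_{i\le e}w(x_i)=\frac12\}$.

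\emph{Step 3: the homotopy.} For $w\in L(P)$ and $0\le t\le\frac12$, give the perfect closure $P'$ of $P[[u]]$ the Gauss seminorm $\sum c_\alpha u^\alpha\mapsto\max w(c_\alpha)t^{|\alpha|}$. Map $W(P)[[u]]$ to $W(P')$ by $u_i\mapsto[u_i]$, and apply Step 1 with $\phi$ the image of $\sigma_u(f)$. We obtain a multiplicative seminorm $|\cdot|_{w,t}$ on $W(P)[[u]]/\sigma_u(p-f)$ which is continuous in $(w,t)$. By \eqref{stable},
\begin{equation}\label{gauss}
\Big|\sum_\alpha[c_\alpha]u^\alpha\Big|_{w,t}=\max_\alpha w(c_\alpha)t^{|\alpha|}.
\end{equation}
Hence $h(w,t)(g)=|\sigma_u(g)|_{w,t}$ defines a continuous map $h:L(P)\times[0,\frac12]\to L(R)$.

An element of $\m^j\setminus\m^{j+1}$ lifts to some $g\in(x_1,\dots,x_e)^j$ whose reduction modulo $p$ has order $j$. For $t=\frac12$ we have $\|\sigma_u(g)\|\le2^{-j}$, and some coefficient of degree $j$ of $\sigma_u(g)$ is a unit. So $h(w,\frac12)(g)=2^{-j}$ by \eqref{stable}. Thus $h(\cdot,\frac12)$ is constant.

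The map $h(\cdot,0)$ is surjective. Indeed, any $v\in L(R)$ is induced by a map $R\to\O_C$ with $C$ complete and algebraically closed. Let $A=W(\O_C^\flat)$, and let $\theta:A\to\O_C$ be Fontaine's map; in characteristic $p$ we have $C^\flat=C$. Every element of $\O_C$ is of the form $\theta([c])$. By (L) we can lift $\tilde R\to\O_C$ to a map $\rho:\tilde R\to A$ which sends each $x_i$ to a Teichm\"uller element. Its reduction gives $P\to\O_C^\flat$ and hence a point $w\in L(P)$. By (L) again, $\rho$ is the composite of $\sigma$ and $W(P)\to A$. The element $\rho(p-f)\in\ker\theta$ is primitive of degree one, so it generates $\ker\theta$. Therefore $h(w,0)=v$.

\emph{Step 4: descent.} It remains to show that $h(w,t)$ depends only on $h(w,0)$ and $t$. Then $h$ descends, along a surjection of compact Hausdorff spaces, to a contraction of $L(R)$.

Suppose that $h(w,0)=h(w',0)$. Embed the two untilts in one field $C$ as above, compatibly with the maps from $R$. By tilting we obtain $\rho,\rho':\tilde R\to A$ with $\theta\rho=\theta\rho'$, where $\rho(p-f)$ and $\rho'(p-f)$ both generate $\ker\theta$. Step 1 is functorial. So we may compute $h(w,t)$ on $A[[u]]$ using $\rho_u$, and $h(w',t)$ using $\rho_u'$.

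Let $g\in\tilde R$. By $u$-adic approximation there are $c_\alpha\in\O_C^\flat$ with
\[
\rho'_u(g)\equiv\sum[c_\alpha]u^\alpha\mod\rho'_u(p-f),
\]
and \eqref{gauss} gives $h(w',t)(g)=\max|c_\alpha|t^{|\alpha|}$. Put $\epsilon_i=\rho(x_i)-\rho'(x_i)\in\ker\theta$. By (L), the substitution $u\mapsto u+\epsilon$ carries $\rho_u'$ to $\rho_u$. Thus
\[
\rho_u(g)\equiv\sum[c_\alpha](u+\epsilon)^\alpha\mod\rho_u(p-f).
\]
Modulo $\rho_u(p-f)$, the generator $\rho(p-f)$ of $\ker\theta$ lies in $(u)$. Hence $|u_i+\epsilon_i|_{w,t}\le t$. The terms of degree at least $r$ together have seminorm at most $t^r$. It follows that $h(w,t)(g)\le\max|c_\alpha|t^{|\alpha|}=h(w',t)(g)$. By symmetry we have equality.
\end{proof}

Until the end of Section \ref{sec:kato}, a \emph{$\Z_p$-scheme} is separated and of finite type over $\Z_p$. It is \emph{vertical} if it lies over $\F_p$. For a $\Z_p$-scheme $Z$ choose a compactification $\bar Z$ with boundary $Z_\infty$, and put
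\[
Z^\an=\bar Z^\beth\setminus\big(Z_\infty^\beth\cup(\bar Z_{\Q_p})^\beth\big),\qquad H^\an_a(Z,\La)=H^a_c(Z^\an,\La)^\vee.
\]
The locally compact space $Z^\an$ consists of the valuations on residue fields of $Z$ with $|\Z_p|\le1$ and $|p|<1$. It does not depend on $\bar Z$. Its formation commutes with quotients by finite groups and turns universal homeomorphisms into homeomorphisms. If $Z$ lies over $\Q_p$, rescaling gives $Z^\an\cong Z^\Berk\times\mathbb R$.

\begin{proposition}\label{acyclic}
Let a finite group $G$ act on a connected regular projective $\Z_p$-scheme $Z$. If $Z$ is flat, then $H^*_c(Z^\an/G,\Z)=0$. If $Z$ is vertical, then $Z^\an/G$ is compact and has the cohomology of a point.
\end{proposition}
\begin{proof}
Let $V$ be regular, separated and essentially of finite type over $\Z_p$. Let $Y\subset V\otimes\F_p$ be closed and nowhere dense in $V$. We claim that $H^*(V^\beth,(V-Y)^\beth;\Z)=0$, and argue by induction on $\dim V$.

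By Mayer--Vietoris, continuity and the Brown--Gersten theorem, we may assume that $V=\Spec R$ is local with closed point in $Y$. The induction hypothesis applies to the punctured spectrum $V'$. The complement of $V'^\beth$ in $V^\beth$ is the set where $\max v(\m)<1$. By rescaling, this is the open cone over $L(R)$. Its cohomology with compact support vanishes by Proposition \ref{link}, and the claim follows.

For flat $Z$, take $Y$ to be the special fibre. For vertical $Z$, pass to the limit over all $Y$ and note that $(\Spec k(Z))^\beth$ is a point. This settles the case of trivial $G$. By Floyd's theorem \cite[III.7]{Br72}, the quotient of a $\Z$-acyclic compact Hausdorff space by a finite group is $\Z$-acyclic. Apply it to $Z^\an$ in the vertical case, and to the one-point compactification of $Z^\an$ in the flat case.
\end{proof}

We now compare the two homology theories. On $\Z_p$-schemes, the map from $\La$ to the presheaf $Y\mapsto R\Gamma(Y^\beth,\La)$ becomes a quasi-isomorphism after $h$-sheafification. Indeed, this can be checked on valuation rings \cite{GK15}, and by continuity on those of finite rank. For these the space of valuations is a point or a chain of closed intervals. The $h$-cohomology of $\La$ is its \'etale cohomology \cite[Sec. 10]{SV96}. We thus obtain a functorial map $R\Gamma(Y^\beth,\La)\to R\Gamma_\et(Y,\La)$.

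Apply it to the square formed by $\bar Z$, $Z_\infty$ and their generic fibres, take total fibres, and dualize. By \eqref{locdual} the result is a map
\[
\gamma:H^\et_a(Z,\La)\to H^\an_a(Z,\La).
\]
Any two compactifications are dominated by a third, so $\gamma$ does not depend on $\bar Z$. By functoriality it commutes with proper push-forward, restriction to open subsets and localization sequences.

\section{The Kato conjectures}\label{sec:kato}

We first recall the published results which we use.

\begin{theorem}[Jannsen \cite{Ja16}, Kerz--Saito {\cite[Sec. 8]{KS12}}]\label{known}\leavevmode
\begin{enumerate}
\item For $X$ smooth and projective over $K$, restriction defines a map $KC(X)\to\bigoplus_{v\in P_K}KC(X_v)$. Its cone has homology only in degree $1$.
\item If $Z$ is regular, flat and proper over $\O_v$ and $v\nmid n$, then $KC(Z)$ is acyclic.
\end{enumerate}
\end{theorem}

The rest of this section proves the following local statement, in which $n$ is arbitrary.

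\begin{theorem}\label{local}
For every $\Z_p$-scheme $Z$ there are isomorphisms $KH_a(Z)\cong H_a^\an(Z,\La)$ which carry the map $H^\et_a(Z,\La)\to KH_a(Z)$ of \eqref{JSseq} to $\gamma$. In particular:
\begin{enumerate}
\item if $Z$ is regular, flat and projective, then $KC(Z)$ is acyclic;
\item if $Z$ lies over $\Q_p$, then $KH_{a+1}(Z)\cong H^a_c(Z^\Berk,\La)^\vee$.
\end{enumerate}
\end{theorem}

We begin with an affine Lefschetz theorem. Deducing such a theorem from the vanishing of derived Hodge cohomology is in the spirit of \cite{CZ}. The use of a $p$-derivation to exploit regularity is as in \cite{Sa22}.

\begin{lemma}\label{lefschetz}
Let $U$ have pure $\delta$-dimension $N$. Suppose that $U$ is smooth and affine over $\F_p$ or $\Q_p$, or that $U=Z-H$ with $Z$ regular, flat and projective over $\Z_p$ and $H$ a flat ample effective divisor. Then $H^\et_a(U,\La)=0$ for $a<N$.
\end{lemma}
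\begin{proof}
We may assume that $n$ is prime. If $n$ is invertible on $U$, the group is $H_\et^{2N+1-a}(U,\mu_n^{\otimes N})$. It vanishes by the affine Lefschetz theorems of Artin and Gabber (see \cite[Sec. 1]{KS12}). If $n=p$ and $U$ is vertical, the group is $H_\et^{N+1-a}(U,\Omega^N_{\log})$. It vanishes because $\Omega^N_{\log}$ has a two-term resolution by copies of $\Omega_U^N$.

It remains to treat $U=Z-H$ and $n=p$. The scheme $Y=Z\otimes\F_p$ is a local complete intersection of dimension $e=N-1$. Embed $Z$ in a projective space $\PP$ over $\Z_p$, with ideal $J$. Let $\mathcal N$ be the restriction of the normal bundle to $Y$.

We claim that the Frobenius pull-back $F^*\mathcal N$ is globally generated. The standard Frobenius lift of $\PP$ defines a $p$-derivation $\delta_p$ along $Y$. It induces a Frobenius-linear map $J/J^2\to\O_Y$, that is, a section of $F^*\mathcal N$. The vector fields on $\PP$ give further sections. Let $y\in Y$ be closed. As $Z$ is regular, a non-zero element of $J/\m_yJ$ is represented by some $g\notin\m_y^2$. Either $dg(y)\neq0$, or $g$ is a unit multiple of $p$ modulo $\m_y^2$. In the second case $\delta_p(g)$ is a unit. Since $k(y)$ is perfect, the claim follows. In particular $\mathcal N$ is nef.

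Let $\mathcal E$ be coherent on $Y$. Then $\mathrm{Sym}^i\mathcal N\otimes\mathcal E(jH)$ has no higher cohomology once $j$ exceeds a bound independent of $i\ge0$. For large $i$ this is Fujita's vanishing theorem \cite{Fu83} on $\PP(\mathcal N)$, and for the remaining $i$ it is Serre's. The complex $\mathbb L^r_Y:=(\bigwedge^rL_{Y/\F_p})[-r]$ is an iterated extension of the complexes $(\mathrm{Sym}^{r-b}\mathcal N)^*\otimes\Omega^b_{\PP}[-b]$ with $0\le b\le r$. After replacing $H$ by a multiple, Serre duality therefore gives
\[
R\Gamma(Y,\mathbb L_Y^r(-jH))\in D^{\ge e}\qquad(r\ge0,\ j\ge1).
\]
Put $Y'=Y\cap H$ and consider the triangle $L_Y|_{Y'}\to L_{Y'}\to\O_{Y'}(-H)[1]$. It shows that the fibre of $\mathbb L^r_Y\to\mathbb L^r_{Y'}$ is an iterated extension of $\mathbb L_Y^r(-H)$ and of the $\mathbb L_Y^{r-j}(-jH)|_{Y'}[-1]$ for $1\le j\le r$. So the complex $\Phi^r$ of derived global sections of this fibre lies in $D^{\ge e}$.

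Let $C=\C_p$ and let $\xi$ generate the kernel of $\theta:W(\O_C^\flat)\to\O_C$. Let $\Pi$ be the fibre of the restriction map between the derived prismatic cohomologies modulo $p$ of the $p$-adic completions of $Z_{\O_C}$ and $H_{\O_C}$. We use three results of Bhatt and Scholze \cite[Constr. 7.6, Thm. 9.1, Rem. 9.3]{BS22}:
\begin{itemize}
\item $\Pi$ is derived $\xi$-complete;
\item $\Pi/\xi$ has an exhaustive increasing filtration with graded pieces $\Phi^r\otimes_{\F_p}\O_C/p$, $r\geq 0$;
\item the map $\Pi^{\varphi=1}\to\Pi[1/\xi]^{\varphi=1}$ is the specialization map $R\Gamma_c(U_{\bar\F_p},\F_p)\to R\Gamma_c(U_C,\F_p)$.
\end{itemize}
Thus $\Pi/\xi\in D^{\ge e}$. Hence $\Pi\in D^{\ge e}$, and $H^e(\Pi)$ has no $\xi$-torsion. So the source and target of the specialization map lie in $D^{\ge e}$, and the map is injective on $H^e$. By Hochschild--Serre the same holds over $\F_p$ and $\Q_p$. The lemma now follows from the exact sequence
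\[
H^{a-1}_c(U_{\Q_p},\F_p)\to H^\et_a(U,\F_p)^\vee\to H^a_c(U_{\F_p},\F_p)\to H^a_c(U_{\Q_p},\F_p).\qedhere
\]
\end{proof}

A \emph{log pair} $(Y,D)$ consists of an equidimensional regular projective $\Z_p$-scheme $Y$, either flat or vertical, and a simple normal crossing divisor $D=D_1+\dots+D_r$. The $D_i$ are regular but may be disconnected. If $Y$ is flat, we require the support of $D$ to contain the special fibre. The \emph{strata} are the connected components of the intersections of the $D_i$, including those of $Y$ itself. We speak of a \emph{$G$-log pair} if a finite group $G$ acts on $Y$ and preserves each $D_i$.

Resolve the extension by zero from $(Y-D)^\an/G$ by the constant sheaves on the quotients of the strata. Proposition \ref{acyclic} then gives
\begin{equation}\label{config}
H^\an_a((Y-D)/G,\La)=H_a(C_\bullet\otimes\La).
\end{equation}
Here $C_j$ is the free abelian group on the $G$-orbits of vertical strata of codimension $j$, and the differential is the usual alternating sum of inclusions.

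\begin{lemma}\label{dejong}
Every integral $\Z_p$-scheme $Z$ has a dense open subscheme $U$ for which there are a $G$-log pair $(Y,D)$ and a finite universal homeomorphism $(Y-D)/G\to U$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is normal, lies over $\F_p$ or $\Q_p$, and is dense in an integral projective $\Z_p$-scheme $\bar Z$. We need the following form of de Jong's theorem \cite[Thm. 5.13]{dJ97}.
\begin{enumerate}
\item[$(*)$] Let a finite group $G_0$ act on an integral projective $\Z_p$-scheme $\bar Z$, and let $Z\subset\bar Z$ be dense and open. Then there are a projective Galois alteration $(Y,G)\to(\bar Z,G_0)$ with $Y$ regular, and a $G$-strict normal crossing divisor $D$, such that $Y-D$ maps quasi-finitely into $Z$.
\end{enumerate}
Here \emph{Galois} means that $G$ surjects onto $G_0$ and that $k(Y)^G$ is purely inseparable over $k(Z)^{G_0}$. We have added the quasi-finiteness, so we go through de Jong's induction.

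If $k(Z)$ is finite over $\F_p$ or $\Q_p$, normalization suffices. Otherwise, after an equivariant modification and after shrinking $Z$, there is an equivariant map $\bar Z\to P$ of integral projective schemes whose generic fibre is a geometrically irreducible curve. By \cite[Thm. 2.4]{dJ97} there is a Galois alteration $(Y_1,G_1)$ of $(\bar Z,G_0)$ which is a projective quasi-split semistable curve over an alteration $P_1$ of $P$. Its generic fibre is smooth. It has disjoint sections through the smooth locus, permuted by $G_1$, whose complement in the generic fibre maps into $Z$.

The map of generic fibres is finite. So over some dense open $V\subset P_1$ the curve $Y_1$ is smooth, and the complement of the sections maps quasi-finitely into $Z$. Apply the induction hypothesis to $V\subset P_1$ and to the image of $G_1$ in $\mathrm{Aut}(P_1)$. This gives $(P_2,D_2)$. The fibre product of the two groups acts on $Y_1\times_{P_1}P_2$ and makes it a Galois alteration of $\bar Z$. By \cite[Prop. 5.11]{dJ97} this curve has an equivariant projective resolution $Y$, unchanged over $P_2-D_2$, on which the sections and the preimage of $D_2$ form a normal crossing divisor $D$. Blowing up its strata in order of increasing dimension makes $D$ a sum of regular $G$-stable divisors and does not change $Y-D$. This proves $(*)$.

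Now take $G_0$ trivial. By Zariski's main theorem, $(Y-D)/G$ is open in the normalization of $Z$ in a finite purely inseparable extension. Let $U$ be its image in $Z$.
\end{proof}

By \eqref{config}, Lemma \ref{dejong} and noetherian induction, all groups $H_a^\an(Z,\La)$ are finite. For a prime $\ell$, possibly $\ell=p$, we can therefore pass to the limit over $\La=\Z/\ell^r\Z$. This gives homology theories $H^\et_*(-,\Z_\ell)$ and $H^\an_*(-,\Z_\ell)$ with finitely generated values.

A hyperplane section $H$ of a log pair is \emph{transversal} if it meets all vertical strata transversally. At every closed point the smallest stratum is vertical. So $(Y,D+H)$ and $(H,D\cap H)$ are again log pairs, and $H$ meets flat strata in flat schemes. By Bertini's theorem, such an $H$ exists after an unramified extension of $\Z_p$.

\begin{lemma}\label{ample}
Let $(Y,D)$ be a log pair of dimension $N$, let $H$ be transversal, and put $V=Y-D-H$. Then $\gamma:H^\et_a(V,\Z_\ell)\to H^\an_a(V,\Z_\ell)$ is surjective for all $a$. For $a=N$ its kernel is finite.
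\end{lemma}
\begin{proof}
Let $Z$ be a stratum of dimension $e$. Let $V'$ be obtained from $Z-H$ by removing some of the $D_i$ which do not contain $Z$. We claim that $H_a^\et(V')=0$ for $a<e$, that $H^\an_a(V')=0$ for $a\ne e$, and that $\gamma$ is surjective in degree $e$.

For $V'=Z-H$ the first assertion is Lemma \ref{lefschetz}. By Proposition \ref{acyclic}, $H^\an_*(Z-H)=0$ if $Z$ is flat. The same holds if $Z$ is vertical and $e\ge2$, since then $Z\cap H$ is connected. For $e=0$ the claim is clear. For a vertical curve, the only non-zero group is $H_1^\an(Z-H)=\ker[H_0(Z\cap H)\to H_0(Z)]$. The two theories agree on these groups $H_0$, so $\gamma$ is surjective.

In general, write $V'=V_1-V_2$ with $V_2=V_1\cap D_i$, and use induction on the number of divisors removed. The vanishing statements follow from localization. In both theories we then have an exact sequence $H_e(V_1)\to H_e(V')\to H_{e-1}(V_2)\to0$, which gives the surjectivity.

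It remains to show that the rank of $H^\et_N(V,\Z_\ell)$ is at most that of $H^\an_N(V,\Z_\ell)$. Suppose first that $Y$ is flat. Then $V$ is smooth and affine of dimension $N-1$ over $\Q_p$. The two ranks are the dimensions of $H^{N-1}_c(V_{\bar\Q_p},\Q_\ell)^{G_{\Q_p}}$ and $H^{N-1}_c(V^\Berk,\Q_\ell)$. These spaces are isomorphic by a theorem of Berkovich \cite{Be00}, which includes the case $\ell=p$.

If $Y$ is vertical, the first rank is the dimension of the Frobenius invariants in $H^N_c(V_{\bar\F_p},\Q_\ell)$. Frobenius does not have the eigenvalue $1$ on $H^q$ of a smooth projective variety if $q>0$. For $\ell\ne p$ this is due to Deligne. For $\ell=p$ it follows from \cite{KM74}, because \'etale cohomology is the unit root part of crystalline cohomology. In the spectral sequence of the strata of $(Y,D+H)$, the generalized eigenspace for $1$ thus reduces to the dual of $C_\bullet\otimes\Q_\ell$. We conclude by \eqref{config}.
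\end{proof}

The next lemma disposes of the group without inverting its order.

\begin{lemma}\label{serre}
For every $G$-log pair $(Y,D)$ there are a log pair $(Y',D')$ of the same dimension $N$ and a proper map $Y'-D'\to(Y-D)/G$ which is surjective on $H_*^\an(-,\Z_\ell)$.
\end{lemma}
\begin{proof}
Let $\PP=\PP(\Z_p[G]^{\oplus N+1})$, of relative dimension $m$. In its special fibre, the locus where $G$ does not act freely has codimension greater than $N$. Embed $E=(Y\times\PP)/G$ in a projective space. Over the image $E^\circ$ of the free locus the quotient map is \'etale. So $E^\circ$ is regular, and the $D_i$ induce a simple normal crossing divisor on it. The special fibre of $E-E^\circ$ has dimension less than $m$.

Each orbit of vertical strata of codimension $j$ gives an irreducible closed subvariety of $E$ of dimension $m+N-j$. Choose a prime $q$ such that all these subvarieties remain irreducible over the $\Z_q$-extension of $\F_p$. By Bertini's theorems over this infinite field, there is a linear subspace of codimension $m$, defined over a finite subfield $k'$, with the following properties. It misses $E-E^\circ$, it meets all these subvarieties transversally, and it meets those with $j<N$ in irreducible varieties. It meets those with $j=N$ in non-empty finite sets, as they are projective.

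Lift the subspace to $W(k')$. Let $Y'$ be its intersection with $E_{W(k')}$, viewed as a $\Z_p$-scheme. Let $D_i'$ be the preimage of $D_i/G$ under $Y'\to Y/G$. By transversality at the closed points, $(Y',D')$ is a log pair of dimension $N$, whose vertical strata are the components of the intersections just described. Hence the map $C'_\bullet\to C_\bullet$ of the complexes in \eqref{config} is bijective in degrees below $N$ and surjective in the top degree $N$. It is therefore surjective on homology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We may assume that $n=\ell^r$. Let $z\in Z$ and $N=\delta(z)$. For either theory, write $H_a(z)$ for the colimit of the $H_a(U)$ over the dense open subsets $U$ of the closure of $z$. Those $U$ which are as in Lemma \ref{dejong} are cofinal, and so are those which are smooth and affine over $\F_p$ or $\Q_p$.

First, $\gamma:H^\et_a(z,\Z_\ell)\to H^\an_a(z,\Z_\ell)$ is surjective. Indeed, let $\beta\in H^\an_a(U,\Z_\ell)$. By Lemmas \ref{dejong} and \ref{serre} we may assume that $\beta=g_*\beta'$, where $g:U'=Y'-D'\to U$ is proper and $(Y',D')$ is a log pair of dimension $N$. Enlarging $k'$ in the last proof, we find a transversal $H\subset Y'$. By Lemma \ref{ample}, $\beta'|_{U'-H}$ lies in the image of $\gamma$. Hence so does the restriction of $\beta$ to the dense open set $U-g(H\cap U')$.

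Next, for $a=N$ the kernel is torsion. Let $\alpha\in H_N^\et(U,\Z_\ell)\otimes\Q$ satisfy $\gamma(\alpha)=0$, with $\pi:Y-D\to U$ as in Lemma \ref{dejong}. After an unramified extension of $Y$, whose Galois group we add to $G$, there is a transversal $H\subset Y$. In both theories, $\pi_*$ identifies the $G$-invariants in the rational homology of $Y-D$ with the rational homology of $U$. So $\alpha=\pi_*\alpha'$ with $\gamma(\alpha')=0$. By Lemma \ref{ample}, $\alpha'$ vanishes on $Y-D-H$. Thus $\alpha$ vanishes on a dense open set.

By Lemma \ref{lefschetz} and the surjectivity, both $H^\et_a(z,\Z_\ell)$ and $H^\an_a(z,\Z_\ell)$ vanish for $a<N$. Together with \eqref{config}, this shows that $H^\an_a(z,\La)=0$ for $a\ne N$. It also shows that $H_N(z,\La)=H_N(z,\Z_\ell)/\ell^r$ in both theories.

Put $A=H_N^\et(z,\Z_\ell)$, so that $A/\ell^r=H_\et^{N+1}(k(z),\Z/\ell^r(N))$. By the theorems of Rost--Voevodsky and Bloch--Gabber--Kato, the groups $H_\et^N(k(z),\Z/\ell^s(N))$ are generated by symbols. Hence the maps $\ell^s:A/\ell^r\to A/\ell^{r+s}$ are injective, and the torsion of $A$ maps to zero in $A/\ell^r$. We conclude that
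\[
\gamma:H^\et_N(z,\La)\xrightarrow{\ \cong\ }H^\an_N(z,\La).
\]

Thus the niveau spectral sequence of $H^\an_*(Z,\La)$ has a single non-zero row, and $\gamma$ identifies $KC(Z)$ with this row. This proves the first assertion. Part (1) follows from Proposition \ref{acyclic}, and part (2) from $Z^\an\cong Z^\Berk\times\mathbb R$.
\end{proof}

\section{Main theorem: the long exact sequence}

We return to the situation of Theorem \ref{main}. Choose a finite non-empty $T_0\subset S$ containing the archimedean places, such that $\X$ extends to a flat projective scheme over $\O_{T_0}$ for which all $v\in S-T_0$ are good. This model is regular. In this section $T\subset T'$ denote finite sets between $T_0$ and $S$, and $\X_T$ is the restriction of the model to $\O_T$.

\begin{proposition}\label{compact}
For $a\ge0$ the map $H_aM_c(T)\to H_aM_c^\et(T)\cong H^{a+1}_\et(\X_T,\La)^\vee$ is an isomorphism.
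\end{proposition}
\begin{proof}
It suffices to show that the cone of $Q(\X_T)\to\bigoplus_{v\in T}Q(X_v)$ has homology only in degree $0$. By d\'evissage we may assume that $n$ is prime. Filter the cone by niveau, with the filtration on the source shifted by one. The rows of its $E^1$-page are then the cones of the maps between the rows of \eqref{niveau}. We show that $E^2$ is concentrated at $(i,j)=(1,-1)$.

Consider first the row $j=-1$. The two surjections
\[
KC(\X_T)\to KC(X),\qquad\bigoplus_{v\in T}KC(X_v)\oplus\bigoplus_{v\notin T}KC(\X_T\otimes\O_v)\to\bigoplus_{v\in P_K}KC(X_v)
\]
have the same kernel, namely the sum of the Kato complexes of the closed fibres. The complexes $KC(\X_T\otimes\O_v)$ are acyclic, by Theorem \ref{known}(2) if $v\nmid n$ and by Theorem \ref{local}(1) if $v\mid n$. So the row is quasi-isomorphic to the cone in Theorem \ref{known}(1), which has homology only in degree $1$.

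The rows $j\le-2$ vanish unless $n=2$ and $K$ has real places. In that case only $X$ and the $X_v$ with $v$ real contribute. Their rows are the Gersten complexes of the Zariski sheaves $\mathcal H^q(\Z/2)$, where $q=d+1-j\ge d+3$. This exceeds the virtual cohomological dimension of the function fields. The rows therefore compute the cohomology with coefficients in $\Z/2$ of the real spectra \cite[\S19]{Sc94}. The real spectrum of $X$ is the disjoint union of those of its base changes to the real closures of $K$, one for each real place. Its cohomology is invariant under extensions of real closed fields. Hence the cones of these rows are acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Write $\X_{\O_v}=\X_T\otimes\O_v$ for $v\in S-T$, and put
\[
P(T,T')=\bigoplus_{v\in T}\tilde M(X_v)\oplus\bigoplus_{v\in T'-T}M(\X_{\O_v}),\qquad P(T)=\bigoplus_{v\in T}\tilde M(X_v)\oplus\prod_{v\in S-T}M(\X_{\O_v}).
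\]
By localization, the maps $M(\X_T)\to M(\X_{T'})$ and $P(T,T')\to P(T',T')$ have the same fibre. It is the sum of the cycle complexes of the fibres of $\X_T$ over $T'-T$. Hence
\[
\fib[M(\X_T)\to P(T,T')]\simeq M_c(T').
\]
By Proposition \ref{compact}, the homology of this complex in degree $a\ge0$ is the finite group $H_\et^{a+1}(\X_{T'},\La)^\vee$. On the \'etale side, the projections between the $P(T,T')$ for varying $T'$ induce the natural maps on cohomology with compact support. By Proposition \ref{etdual} the transition maps are therefore dual to restriction.

Now $P(T)$ is the homotopy limit of the $P(T,T')$, and $\varprojlim^1$ vanishes on finite groups. So for $a\ge0$,
\begin{equation}\label{limit}
H_a\fib[M(\X_T)\to P(T)]\cong\varprojlim_{T'}H_\et^{a+1}(\X_{T'},\La)^\vee=H_\et^{a+1}(\X,\La)^\vee.
\end{equation}
These isomorphisms are compatible with enlarging $T$. The colimit of the $M(\X_T)$ is $M(\X)$. By Lemma \ref{inj}, the colimit of the $H_aP(T)$ is the restricted product, which is zero for $a=0$. The colimit over $T$ of the long exact sequences of the fibres in \eqref{limit} is thus the required sequence. Proposition \ref{etdual} identifies the map out of the restricted product.

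(2) By (1), $\Sha_a(\X,\La)$ is the image of $H_\et^{a+1}(\X,\La)^\vee\to H_aM(\X)$. By construction this map factors as
\begin{equation}\label{factor}
H_\et^{a+1}(\X,\La)^\vee\to H_\et^{a+1}(\X_{T_0},\La)^\vee=H_aM_c(T_0)\to H_aM(\X_{T_0})\to H_aM(\X).
\end{equation}
The second group is finite, so $\Sha_a(\X,\La)$ is finite. The construction in (1) applies equally to $M^\et$, and the cycle map between the two long exact sequences is the identity on the terms $H_\et^{a+1}(\X,\La)^\vee$. The two kernels are thus compatible quotients of the same group. This gives the surjection.

(3) By \eqref{factor}, the image of the restricted product in the profinite group $H_\et^{a+1}(\X,\La)^\vee$ is open. So the dual of the quotient $\Sha_a(\X,\La)$ is the annihilator of this image. The pairing is a finite sum of local pairings, which gives the first assertion. If $v$ is a finite place of a number field, then \eqref{JSseq} and Theorem \ref{local}(2) give an exact sequence
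\[
\CH^{d+1}(X_v,a+1,\La)\to H_\et^{a+1}(X_v,\La)^\vee\xrightarrow{\ \gamma\ }H^{a+1}(X_v^\Berk,\La)^\vee.
\]
Its dual is the second assertion.
\end{proof}

\begin{remark}\label{lower}
Conjecture \ref{conj} is false for $1\le i\le d$ and $a=0$, for a classical reason. Let $E/\Q$ be the Jacobian of Selmer's cubic and let $n=3$. There is a class $s$ in the $3$-Selmer group which does not come from $E(\Q)$. Locally $s$ is the Kummer image of a point $P_v$. The origin $O$ makes $H^1(\Q,E[3])$ a direct summand of $H^2_\et(E,\mu_3)$, and the cycles $(P_v)-(O)$ have the classes $s_v$. By reciprocity their family is orthogonal to all global classes. If it came from a global cycle, then $s$ would agree everywhere locally with the image of a rational point. This is impossible, because $H^1(\Q,E[3])$ injects into the product of its localizations \cite[I.9]{Mi06}. The projective bundle formula transports the example to $E\times\PP^{d-1}$ and to every $1\le i\le d$. It does not contradict the conjectures of \cite{CT99}, which require orthogonality with divisible coefficients.
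\end{remark}

\section{A uniform bound for the Tate--Shafarevich groups}

In this section $K$ is a number field and $S=P_K$. We call a family of groups \emph{bounded} if a single positive integer kills all its members. For Galois cohomology, $\Sha^i(K,-)$ denotes the group of classes which vanish at all finite places. For a fixed prime, the next lemma is Serre's argument \cite{Se71}; see also \cite[Sec. 1]{Ja16}. For large primes we use a theorem of Nori in its place.

\begin{lemma}\label{sha1}
Let $Y$ be smooth and projective over $K$, and let $q\neq2s$. Then the groups $\Sha^1(K,H^q_\et(\bar Y,\mu_n^{\otimes s}))$, $n\ge1$, form a bounded family.
\end{lemma}
\begin{proof}
Let $L_\ell$ be $H_\et^q(\bar Y,\Z_\ell(s))$ modulo torsion. Since $H^*(Y(\C),\Z)$ has finite torsion, it suffices to treat the modules $L_\ell/\ell^r$. Let $G_\ell$ be the image of $G_K$ in $\mathrm{GL}(L_\ell)$. By Chebotarev's theorem, $\Sha^1(K,L_\ell/\ell^r)\subset H^1(G_\ell,L_\ell/\ell^r)$. By Deligne, the eigenvalues $\lambda_i$ of a Frobenius element $g$ at a place of good reduction prime to $\ell$ are algebraic numbers independent of $\ell$. They all have the same absolute value, which is not $1$. Hence
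\begin{equation}\label{eigen}
\lambda_i\ne\lambda_j/\lambda_k\quad\text{for all }i,j,k.
\end{equation}

Fix $\ell$, and let $\mathfrak g\subset\mathrm{End}(L_\ell\otimes\Q)$ be the Lie algebra of $G_\ell$. By Lazard's theorem, the groups $H^i(G_\ell,L_\ell)$ are finitely generated and rationally equal to $H^i(\mathfrak g,L_\ell\otimes\Q)^{G_\ell}$. The element $g$ acts on $\mathrm{Hom}(\bigwedge^i\mathfrak g,L_\ell\otimes\Q)$ with non-zero weight. So the groups $H^i(G_\ell,L_\ell)$ are finite, and $H^1(G_\ell,L_\ell/\ell^r)$ is bounded as $r$ varies.

By d\'evissage it remains to show that $H^1(G_\ell,V)=0$ for $V=L_\ell/\ell$ and large $\ell$. Fix the place defining $g$. For large $\ell$, condition \eqref{eigen} persists modulo $\ell$. Thus $g$ has no common eigenvalue on $V$ and $\mathrm{End}(V)$. Let $\bar G$ be the image of $G_\ell$ in $\mathrm{GL}(V)$. The congruence filtration on the kernel of $G_\ell\to\bar G$ has graded pieces contained in $\mathrm{End}(V)$. So this kernel has no non-zero continuous equivariant homomorphism to $V$, and $H^1(G_\ell,V)=H^1(\bar G,V)$.

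A cocycle realizes $\bar G$ as a group of affine transformations of $V$ containing no non-trivial translation. Let $\mathfrak h\subset\mathrm{End}(V\oplus\F_\ell)$ be the span of the logarithms of its elements of order $\ell$. If $\ell$ is large in terms of $\dim V$, then the exponential of every nilpotent element of $\mathfrak h$ lies in the group \cite[Thm. A]{No87}. So $\mathfrak h$ contains no non-zero infinitesimal translation, and it embeds in $\mathrm{End}(V)$.

Since $1$ is not an eigenvalue of $g$ on $V$, we may take the origin to be fixed by $g$. The map $\mathfrak h\to V$ given by the translation part is then $g$-equivariant, hence zero. So all elements of order $\ell$ fix the origin. For large $\ell$ a Sylow $\ell$-subgroup has exponent $\ell$. The class of the cocycle therefore vanishes on it, and hence on $\bar G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
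The group $\CH^{d+1}(X,a,\La)$ vanishes unless $1\le a\le2d+2$. So we may fix $a\ge1$. We first show that the groups $B_n\subset H^{a+1}_\et(X,\Z/n\Z)$ of classes orthogonal to all local cycles form a bounded family.

If $a\geq d$, let $Y=X$. Otherwise let $Y\subset X$ be a smooth linear section of dimension $a$. For finite $v$, the group $KH_{a+2}(Y_v)$ vanishes for dimension reasons. By \eqref{JSseq}, $H_{a+1}M(Y_v)$ surjects onto $H_\et^{a+1}(Y_v,\La)^\vee$. Hence every element of $B_n$ restricts to a class on $Y$ which vanishes at all finite places.

By the weak Lefschetz theorem, $H^i_c(\bar X-\bar Y,\La)=0$ for $i\le a$. So the kernel of $H_\et^{a+1}(X,\La)\to H_\et^{a+1}(Y,\La)$ is a quotient of $H_c^{a+1}(\bar X-\bar Y,\La)^{G_K}$. The module $H_c^{a+1}(\bar X-\bar Y,\La)$ is an extension of a submodule of $H_\et^{a+1}(\bar X,\La)$ by a quotient of $H_\et^a(\bar Y,\La)$. Let $v$ be a place of good reduction for $X$ and $Y$. Since $a\ge1$, Deligne's theorem gives a polynomial $f\in\Z[t]$ with $f(1)\ne0$ such that $f(\mathrm{Frob}_v)$ kills this module for all $n$ prime to $v$. Using two places of different residue characteristics, we see that the kernel is bounded.

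It remains to bound the locally trivial classes in $H_\et^{a+1}(Y,\La)$. The hard Lefschetz maps on $H^*(Y(\C),\Z)$ have finite kernel and cokernel. We can therefore apply Deligne's degeneration argument \cite{De68} modulo bounded families. It shows that a single integer kills all differentials in the Hochschild--Serre spectral sequences of $Y$ and of all $Y_v$, for all $n$. Going down the Hochschild--Serre filtration, we are reduced to bounding the groups
\[
\Sha^i(K,H_\et^{a+1-i}(\bar Y,\La)).
\]
For $i=0$ they vanish, and for $i\ge3$ they are killed by $2$. For $i=1$ they are bounded by Lemma \ref{sha1}, as $a\neq0$. For $i=2$, Tate--Poitou and Poincar\'e duality reduce us, up to a factor $2$, to Lemma \ref{sha1} with $q=2\dim Y-a+1$ and $s=\dim Y+1$.

By Theorem \ref{main}(3), the groups $\Sha_a(X,\Z/n\Z)$ thus have bounded exponent. In particular $\Sha_a(X,\Z/\ell^r\Z)=0$ for all $r$ and almost all $\ell$. For each remaining $\ell$, we can choose $T_0$ independently of $r$. By \eqref{factor}, $\Sha_a(X,\Z/\ell^r\Z)$ is a subquotient of $H_\et^{a+1}(\X_{T_0},\Z/\ell^r\Z)^\vee$. The number of generators of this group is bounded in $r$, because each $H_\et^i(\X_{T_0},\Z_\ell)$ is finitely generated. This bounds the orders. The short exact sequence now follows from Theorem \ref{main}(1).
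\end{proof}

\begin{remark}\label{GW}
The Grunwald--Wang example shows that $\Sha_a$ can be non-zero even under (a), (b) and (c). Let $K=\Q(\sqrt{-17})$ and $X=\PP^d_K$, so that $\CH^{d+1}(X,1,\Z/8\Z)=K^\times/K^{\times8}$. The number $16$ is an eighth power in a field of characteristic zero exactly when one of $-1$, $2$, $-2$ is a square there. This is not the case in $K$. It is the case in every $K_v$: at the dyadic place it holds because $17$ is a square in $\Q_2$. Hence $\Sha_1(X,\Z/8\Z)\ne0$. By Theorem \ref{main}(1), the map from the restricted product to $H^2_\et(X,\Z/8\Z)^\vee$ is then not surjective.
\end{remark}

\end{document}
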